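\documentclass[fleqn]{article}
\usepackage{amsmath,amssymb,latexsym,theorem}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\sExt}{\mathcal{E}xt}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}

\def\pr{\noindent{\bf Proof. }}
\def\eop{\hspace*{\fill}$\Box$}

\title{Non-split vector bundles of rank five on $\PP^7$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A vector bundle on the projective space $\PP^n$ splits if it is a direct sum of line bundles. Non-split bundles of rank $n-1$ exist for every $n\geq 3$, but the published examples of rank less than $n-1$ all live on $\PP^4$ or $\PP^5$. Whether there are such examples in higher dimension is a problem dating from the 1970s. In this paper we prove that over every field of positive characteristic $\PP^7$ carries a non-split vector bundle of rank $5$. The proof has two parts. We first show, in any characteristic, that a locally complete intersection of codimension $3$ which is cut out by $m$ forms gives rise to a vector bundle of rank $m-1$, provided that its normal bundle has determinant $\OO(2d)$, where $d$ is the degree of one of the forms. We then use the Frobenius map to write down six forms on $\PP^7$ which satisfy these conditions and generate a non-saturated ideal.
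\end{abstract}

\section{Introduction}\label{intro}

\subsection{Vector bundles of small rank}\label{history}

We begin with some terminology. Let $K$ be a field and let $R$ be the homogeneous coordinate ring of $\PP^n=\PP^n_K$. A {\em vector bundle} on $\PP^n$ is a locally free sheaf of finite rank. It {\em splits} if it is a direct sum of line bundles. For a coherent sheaf $F$ we put $H^i_*(F):=\bigoplus_{t\in\mathbb{Z}}H^i(\PP^n,F(t))$. If $F$ is a split bundle then $H^i_*(F)=0$ for $0<i<n$.

Let $f_1,\dots,f_m\in R$ be forms and let $Z$ be a closed subscheme of $\PP^n$, with ideal sheaf $\II$. We say that the forms {\em cut out} $Z$ if they generate the sheaf $\II$. In that case the ideal $I=(f_1,\dots,f_m)$ is contained in its {\em saturation} $I^{\mathrm{sat}}=H^0_*(\II)$, possibly properly. The scheme $Z$ is a {\em locally complete intersection of codimension} $c$ if it is non-empty and $\II$ is generated by a regular sequence of length $c$ at every point of $Z$. We do not require $Z$ to be reduced. For such a scheme the {\em conormal sheaf} $\II/\II^2$ is locally free of rank $c$ on $Z$. Its dual is the {\em normal bundle} $N_Z$.

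Non-split bundles on $\PP^n$ are hard to find when the rank is smaller than $n$. Vetter \cite{Ve} and Tango \cite{T1} constructed examples of rank $n-1$ for all $n\geq 3$. Below that rank, the following examples are known. In characteristic $0$ there are the rank $2$ bundle of Horrocks and Mumford on $\PP^4$ \cite{HM} and the rank $3$ bundles of Horrocks on $\PP^5$ \cite{Ho}. In characteristic $2$ there is Tango's rank $2$ bundle on $\PP^5$ \cite{T2}. In every positive characteristic, Mohan Kumar \cite{Ku} found rank $2$ bundles on $\PP^4$, and Mohan Kumar, Peterson and Rao \cite{KPR1} gave a uniform construction of rank $2$ bundles on $\PP^4$ and rank $3$ bundles on $\PP^5$.

It is a long-standing problem whether non-split bundles of rank at most $n-2$ exist on $\PP^n$ for any larger $n$ (see Hartshorne \cite{H79} and Okonek, Schneider and Spindler \cite{OSS}; for the analogous question on regular local rings, see Evans and Griffith \cite{EG}). As far as we know, no example with $n\geq 6$ has been published, over any field. In rank $2$, Hartshorne \cite{H74} conjectured that there is none for $n\geq 7$. The simplest constructions are also known to fail. By Mohan Kumar, Peterson and Rao \cite{KPR2}, a bundle $F$ of rank at most $n-2$ with $H^i_*(F)=0$ for $2\leq i\leq n-2$ splits. So no example can be the cohomology of a monad of split bundles.

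\subsection{The six forms and the scheme they define}\label{forms}

Let $\mathrm{char}(K)=p>0$ and let $q>1$ be a power of $p$. The reader may take $q=p$. We define positive integers $\alpha_i,\beta_i,\gamma_i,\varepsilon_i$ by the following table:
\[
\begin{array}{c|l|l|l}
 & i=1 & i=2 & i=3\\ \hline
\alpha_i & q^4+q^2+q & q^5+q^4-q^3 & q^4+q^3+q^2-q\\
\beta_i & q^4+q^2-q-1 & 2q^2 & q^4-q+1\\
\gamma_i & q^2+q+1 & q^4 & 2q^2+q-1\\
\varepsilon_i & q^5+q^4+q^3+q^2-q & q^4+2q^3+2q^2 & q^5+q^4+q^2+q
\end{array}
\]
Put $\delta:=q^4+2q^2$. These numbers serve only to adjust degrees. All we need from them are the following equalities, valid whenever $\{i,j,k\}=\{1,2,3\}$:
\begin{equation}\label{deg1}
\beta_i+\gamma_i=\delta,\qquad \alpha_i+q\beta_i=q^3\gamma_1,\qquad \delta+q\beta_i=\alpha_j+q\gamma_k=\varepsilon_i,
\end{equation}
\begin{equation}\label{deg2}
\varepsilon_2+\varepsilon_3-(q+1)\alpha_1=q^2\gamma_1.
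\end{equation}
Let $a_1,a_2,a_3,b_1,b_2,b_3,c_2,c_3$ be homogeneous coordinates on $\PP^7$. We define three triples of forms $v=(v_1,v_2,v_3)$, $u=(u_1,u_2,u_3)$ and $x=(x_1,x_2,x_3)$ by
\[v_i:=a_i^{q^3\alpha_i},\qquad u_i:=b_i^{q^3\beta_i}\qquad (i=1,2,3),\]
\[x_1:=\sum_{i=1}^3a_i^{\alpha_i}b_i^{q\beta_i},\qquad x_2:=c_2^{q^3\gamma_2},\qquad x_3:=c_3^{q^3\gamma_3}.\]
By (\ref{deg1}), $x_1$ is homogeneous, and $v_i$, $u_i$, $x_i$ have degrees $q^3\alpha_i$, $q^3\beta_i$, $q^3\gamma_i$.

For a triple $w$ we write $w^{[r]}:=(w_1^r,w_2^r,w_3^r)$. The symbols $\cdot$ and $\times$ stand for the usual scalar and vector products of triples. Since $q$ is a power of the characteristic,
\begin{equation}\label{quadric}
v\cdot u^{[q]}=x_1^{q^3}.
\end{equation}
Finally, we put $f:=u\cdot x$ and define two more triples:
\begin{equation}\label{six}
y:=x^{[q^2]},\qquad g:=f\,u^{[q]}+v\times x^{[q]}.
\end{equation}
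For instance, $g_1=fu_1^q+v_2x_3^q-v_3x_2^q$. By (\ref{deg1}), $f$ is a form of degree $q^3\delta$ and $g_i$ is a form of degree $q^3\varepsilon_i$. The form $y_i$ has degree $q^5\gamma_i$. We denote by $Z_q$ the subscheme of $\PP^7$ cut out by the six forms $y_1,y_2,y_3,g_1,g_2,g_3$.

\subsection{Results}\label{results}

Our main result answers the existence question of Subsection \ref{history} for $n=7$ in every positive characteristic.

\begin{theorem}\label{main}
Let $K$ be any field of positive characteristic. Then there exists a vector bundle $F$ of rank $5$ on $\PP^7_K$ with $H^1_*(F)\neq 0$. In particular, $F$ does not split.
\end{theorem}

\begin{corollary}\label{cor}
Let $K$ be any field of positive characteristic. Then:\\
(1) The space $\PP^7_K$ carries an indecomposable vector bundle of rank $r$, for some $r$ with $2\leq r\leq 5$.\\
(2) The punctured spectrum of $K[[t_1,\dots,t_8]]$ carries a non-free vector bundle of rank $5$.
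\end{corollary}
Both statements are deduced in Section \ref{sec4} from the next two theorems. The first of them, proved in Section \ref{sec2}, makes no assumption on the characteristic.

\begin{theorem}\label{construction}
Let $K$ be any field and $n\geq 4$. Let $Z\subset\PP^n$ be a locally complete intersection of codimension $3$, cut out by non-zero forms $f_1,\dots,f_m$. Put $I:=(f_1,\dots,f_m)$ and $d:=\deg f_1$, and suppose that $\det N_Z\cong\OO_Z(2d)$. Then there exists a vector bundle $F$ of rank $m-1$ on $\PP^n$ such that $I^{\mathrm{sat}}/I$ is a quotient of $H^1_*(F)$.
\end{theorem}
In Section \ref{sec3} we show that $Z_q$ satisfies these hypotheses with $m=6$ and $f_1=y_1$, and that $I^{\mathrm{sat}}\neq I$.

\begin{theorem}\label{scheme}
With the notation of Subsection \ref{forms}, the following hold.\\
(1) The scheme $Z_q$ is a locally complete intersection of codimension $3$ in $\PP^7$.\\
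(2) We have $\det N_{Z_q}\cong\OO_{Z_q}(2\deg y_1)$.\\
(3) The form $f^q$ lies in the saturation of the ideal $(y_1,y_2,y_3,g_1,g_2,g_3)$, but not in the ideal itself.
\end{theorem}

Several earlier ideas enter the proofs. The first step towards Theorem \ref{construction} is Serre's construction \cite{Se}, applied to a sheaf of syzygies. It gives a bundle of rank $m$. Subcanonical schemes of codimension $3$ have been related to vector bundles before, by Okonek \cite{Ok} and Walter \cite{Wa}, through Pfaffian resolutions. The second step lowers the rank by one. The idea of removing a line bundle by means of a map which can only degenerate on a prescribed divisor comes from Mohan Kumar, Peterson and Rao \cite{KPR1}, the work closest to ours. The map we use is modelled on the multiplication on resolutions of length three studied by Buchsbaum and Eisenbud \cite{BE}. The use of the Frobenius map to turn a quadratic expression into a power, as in (\ref{quadric}), goes back to \cite{T2}, \cite{Ku} and \cite{KPR1}.

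\subsection{Problems}

Theorem \ref{main} does not decide Hartshorne's conjecture on bundles of rank $2$. We also leave the following questions open.

\medskip

\noindent
{\bf Problems.} (1) Is the bundle $F$ obtained from $Z_q$ indecomposable? A negative answer would give a non-split bundle of rank at most $4$ on $\PP^7$.\\
(2) Are there non-split bundles of rank at most $n-2$ on $\PP^n$ for some $n\geq 8$?\\
(3) Does $\PP^7$ carry a non-split bundle of rank $5$ in characteristic $0$? By Theorem \ref{construction}, it would be enough to find six forms with the properties listed in Theorem \ref{scheme}.

\section{Proof of Theorem \ref{construction}}\label{sec2}

In this section the hypotheses of Theorem \ref{construction} are in force and $\II$ is the ideal sheaf of $Z$. Put $L:=\bigoplus_{i=1}^m\OO(-\deg f_i)$. Let $\partial:L\rightarrow\OO$ be the map given by $f_1,\dots,f_m$ and let $S$ be its kernel. So we have exact sequences
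\begin{equation}\label{seq}
0\rightarrow S\rightarrow L\rightarrow\II\rightarrow 0,\qquad 0\rightarrow\II\rightarrow\OO\rightarrow\OO_Z\rightarrow 0.
\end{equation}
Outside $Z$ the sheaf $S$ is a subbundle of $L$ of rank $m-1$. At the points of $Z$ it has projective dimension $1$, because $\OO_Z$ has projective dimension $3$ there.

We first extend $S$ to a vector bundle $E$ of rank $m$. Then we construct a surjection from $E$ onto a line bundle. Its kernel will be $F$.

\subsection{A bundle of rank $m$}

We need the fundamental local isomorphism (see Altman and Kleiman \cite[Chapter I, \S 4]{AK}). As $Z$ is a locally complete intersection of codimension $3$, it says that $\sExt^j(\OO_Z,\OO)=0$ for $j\neq 3$ and $\sExt^3(\OO_Z,\OO)\cong\det N_Z$. Together with (\ref{seq}) and the hypothesis on $\det N_Z$, this gives
\begin{equation}\label{localext}
\sExt^1(S,\OO(t))\cong\sExt^3(\OO_Z,\OO(t))\cong\OO_Z(2d+t)\qquad (t\in\mathbb{Z}).
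\end{equation}

\begin{lemma}\label{ext}
For every integer $t$ the natural map
\[\Ext^1(S,\OO(t))\rightarrow H^0(\PP^n,\sExt^1(S,\OO(t)))\]
is bijective.
\end{lemma}
\pr Since $n\geq 4$, we have $H^i_*(\OO)=0$ for $i=1,2,3$. Hence the connecting maps of (\ref{seq}) give isomorphisms
\[\Ext^1(S,\OO(t))\cong\Ext^2(\II,\OO(t))\cong\Ext^3(\OO_Z,\OO(t)).\]
They are compatible with the corresponding isomorphisms of sheaves. The sheaves $\sExt^j(\OO_Z,\OO(t))$ vanish for $j\neq 3$. So, by the local-to-global spectral sequence, the natural map from $\Ext^3(\OO_Z,\OO(t))$ to $H^0(\PP^n,\sExt^3(\OO_Z,\OO(t)))$ is bijective. \eop

\bigskip

By (\ref{localext}) and Lemma \ref{ext}, there is a class $\xi\in\Ext^1(S,\OO(-2d))$ which corresponds to the section $1$ of $\OO_Z$. It defines an extension
\begin{equation}\label{E}
0\rightarrow\OO(-2d)\stackrel{\iota}{\longrightarrow}E\stackrel{\pi}{\longrightarrow}S\rightarrow 0.
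\end{equation}

\begin{lemma}\label{free}
The sheaf $E$ is a vector bundle of rank $m$.
\end{lemma}
\pr From (\ref{E}) we obtain the exact sequence
\[\OO\rightarrow\sExt^1(S,\OO(-2d))\rightarrow\sExt^1(E,\OO(-2d))\rightarrow 0.\]
The first map sends $1$ to the section defined by $\xi$, so it is surjective. Thus $\sExt^1(E,\OO)=0$. By (\ref{E}), every stalk of $E$ has projective dimension at most $1$. A finitely generated module $M$ of projective dimension exactly $1$ over a noetherian local ring $A$ has $\Ext^1_A(M,A)\neq 0$. Therefore every stalk of $E$ is free. The rank of $E$ is $1+(m-1)=m$. \eop

\subsection{A surjection onto a line bundle}

Let $H$ be the hypersurface $f_1=0$, with its scheme structure, and put $H^\circ:=H\setminus Z$. Suppose that $\tau:E\rightarrow\OO(-d)$ is a homomorphism such that
\begin{equation}\label{tau}
\tau\circ\iota:\OO(-2d)\rightarrow\OO(-d)\quad\mbox{is multiplication by } f_1.
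\end{equation}
Then $\tau\circ\iota$ vanishes on $H$, so $\tau$ induces a homomorphism
\[\bar{\tau}:S|_{H^\circ}\rightarrow\OO_{H^\circ}(-d).\]
Since $\partial$ is surjective outside $Z$, the sheaf $S|_{H^\circ}$ is the kernel of $L|_{H^\circ}\rightarrow\OO_{H^\circ}$. This kernel contains the first summand $\OO_{H^\circ}(-d)$ of $L|_{H^\circ}$, because $f_1$ vanishes on $H$.

\begin{lemma}\label{normalize}
There exists a homomorphism $\tau:E\rightarrow\OO(-d)$ which satisfies (\ref{tau}) and is such that $\bar{\tau}$ is the identity on the first summand of $L|_{H^\circ}$.
\end{lemma}
\pr The obstruction to extending $f_1:\OO(-2d)\rightarrow\OO(-d)$ to $E$ is the class $f_1\xi\in\Ext^1(S,\OO(-d))$. By (\ref{localext}) and Lemma \ref{ext} this class is zero, since $f_1$ vanishes on $Z$. So there is a homomorphism $\tau_0$ satisfying (\ref{tau}).

On the first summand, $\bar{\tau}_0$ is multiplication by some $\lambda\in H^0(H^\circ,\OO_H)$. The scheme $H$ is Cohen--Macaulay and $Z$ has codimension $2$ in it. Hence $H^0(H^\circ,\OO_H)=H^0(H,\OO_H)=K$, and $\lambda$ is a constant. Let $\mathrm{pr}_1:L\rightarrow\OO(-d)$ be the first projection and put
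\[\tau:=\tau_0+(1-\lambda)\,\mathrm{pr}_1\circ\pi.\]
As $\pi\circ\iota=0$, condition (\ref{tau}) holds for $\tau$. On the first summand, $\bar{\tau}$ is multiplication by $\lambda+(1-\lambda)=1$. \eop

\begin{prop}\label{surjective}
A homomorphism $\tau$ as in Lemma \ref{normalize} is surjective.
\end{prop}
\pr Outside $H$ surjectivity follows from (\ref{tau}). At the points of $H^\circ$ it follows from the surjectivity of $\bar{\tau}$ and Nakayama's lemma.

Let now $z\in Z$ and $A:=\OO_{\PP^n,z}$. We trivialize $\OO(1)$ at $z$ and denote by $e_1$ the first basis vector of $L_z=A^m$. The complex
\[0\rightarrow A\stackrel{\iota}{\longrightarrow}E_z\stackrel{\pi}{\longrightarrow}A^m\stackrel{\partial}{\longrightarrow}A\]
is a free resolution of $A/\II_z$. Over a local ring, every free resolution is the direct sum of a minimal one and a split exact complex \cite[Theorem 20.2]{Eis}. The minimal resolution of $A/\II_z$ is a Koszul complex $(\bigwedge^\bullet M,\partial)$, with $M$ free of rank $3$. Comparing ranks, we see that the split exact summand vanishes in degrees $0$ and $3$. So we may assume the following:
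\begin{itemize}
\item $M$ is a direct summand of $A^m$ and $\bigwedge^2M$ is a direct summand of $E_z$;
\item on these summands $\partial$ and $\pi$ are the Koszul differentials;
\item $\iota(1)=\partial e$ for a generator $e$ of $\bigwedge^3M$.
\end{itemize}
The pairing $M\times\bigwedge^2M\rightarrow\bigwedge^3M$ is perfect. Hence there exists $t\in M$ such that
\begin{equation}\label{t}
t\wedge w=\tau(w)\,e\qquad\mbox{for all } w\in{\textstyle\bigwedge^2}M.
\end{equation}
From $t\wedge e=0$ and the Leibniz rule we get $(\partial t)\,e=t\wedge\partial e$. By (\ref{t}) and (\ref{tau}), the right-hand side is $f_1e$. Thus $\partial t=f_1=\partial e_1$. By exactness,
\[e_1-t=\pi(b)\qquad\mbox{for some } b\in E_z.\]
We claim that $\tau(b)$ is a unit of $A$.

Let $W$ be the open subscheme of $\mathrm{Spec}(A/f_1A)$ obtained by removing $Z$. It is non-empty, since $Z$ has codimension $2$ in $H$. Over $W$ we have $\partial e_1=\partial t=0$, so both $e_1$ and $t$ are sections of $S|_W$. Locally on $W$ there is a section $s$ of $M$ with $\partial s=1$. Then $\pi(s\wedge t)=(\partial s)\,t-(\partial t)\,s=t$. Since $t\wedge s\wedge t=0$, formula (\ref{t}) gives
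\[\bar{\tau}(t)=\tau(s\wedge t)=0.\]
Therefore $\tau(b)=\bar{\tau}(e_1)-\bar{\tau}(t)=1$ on $W$. As $W\neq\emptyset$, the element $\tau(b)-1$ lies in a prime ideal of $A$, hence in the maximal ideal. This proves the claim, and $\tau$ is surjective at $z$. \eop

\subsection{End of the proof}

Put $F:=\ker(\tau)$. By Lemma \ref{free} and Proposition \ref{surjective}, $F$ is a vector bundle of rank $m-1$ and the sequence
\[0\rightarrow F\rightarrow E\rightarrow\OO(-d)\rightarrow 0\]
is exact. Since $H^1_*(\OO)=0$, the map $H^1_*(F)\rightarrow H^1_*(E)$ is surjective. Since also $H^2_*(\OO)=0$, sequence (\ref{E}) gives $H^1_*(E)\cong H^1_*(S)$. By (\ref{seq}), $H^1_*(S)$ is the cokernel of $H^0_*(L)\rightarrow H^0_*(\II)$, which is $I^{\mathrm{sat}}/I$. This completes the proof of Theorem \ref{construction}.

\section{Proof of Theorem \ref{scheme}}\label{sec3}

We return to the notation of Subsection \ref{forms}. We write $Z$ for $Z_q$ and $\II$ for its ideal sheaf, and we put $\CC:=\II/\II^2$. A triple of indices $(i,j,k)$ is always a cyclic permutation of $(1,2,3)$.

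We first find four relations in $\CC$. They give claim (1) at once, and claim (2) after a short computation in the exterior algebra of $\CC$. Claim (3) is proved last.

\subsection{Relations in the conormal sheaf}

Put $\varphi:=f^q=u^{[q]}\cdot x^{[q]}$ and $h:=v\cdot u^{[q]}$. By (\ref{quadric}) we have $h=y_1^q$.

\begin{lemma}\label{identities}
The following polynomial identities hold:
\begin{eqnarray}
v\cdot g & = & fh,\label{id1}\\
u^{[q]}\times g & = & \varphi\,v-h\,x^{[q]},\label{id2}\\
v^{[q]}\times y & = & g^{[q]}-\varphi\,u^{[q^2]},\label{id3}\\
u^{[q^2]}\cdot y & = & \varphi^q.\label{id4}
\end{eqnarray}
\end{lemma}
\pr Identity (\ref{id1}) follows from (\ref{six}), as $v\cdot(v\times x^{[q]})=0$. For (\ref{id2}) we use the expansion of the double vector product:
\[u^{[q]}\times g=u^{[q]}\times(v\times x^{[q]})=(u^{[q]}\cdot x^{[q]})\,v-(u^{[q]}\cdot v)\,x^{[q]}.\]
Raising the entries of $g$ to the $q$-th power gives (\ref{id3}). Raising $f$ to the $q^2$-th power gives (\ref{id4}). \eop

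\begin{lemma}\label{support}
The support of $Z$ is the set $x_1=c_2=c_3=0$, which has pure codimension $3$. At each of its points at least one of the forms $u_i$, $v_i$ is non-zero. Moreover, $\varphi\in H^0_*(\II)$.
\end{lemma}
\pr We have $y_i=x_i^{q^2}$, and every $g_i$ lies in the ideal $(x_1,x_2,x_3)$. So the support of $Z$ is as stated. It is a hypersurface in the space $\PP^5$ given by $c_2=c_3=0$. At each point of this $\PP^5$ some $a_i$ or $b_i$ is non-zero, which gives the second assertion.

The form $\varphi$ belongs to $\II$ where $v_i\neq 0$, by (\ref{id2}) and the equality $h=y_1^q$. It belongs to $\II$ where $u_i\neq 0$, by (\ref{id3}). The remaining points are outside $Z$, and there $\II=\OO$. \eop

\bigskip

Let $U_i$ and $V_i$ be the open subschemes of $Z$ where $u_i\neq 0$ and $v_i\neq 0$ respectively. Put $U:=U_1\cup U_2\cup U_3$ and $V:=V_1\cup V_2\cup V_3$. By Lemma \ref{support}, $Z=U\cup V$.

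A form of degree $e$ in $H^0_*(\II)$ defines a section of $\CC(e)$, which we mark with a bar. All formulas below are homogeneous, and each is to be read in the appropriate twist of $\CC$ or of an exterior power of $\CC$.

Since $q\geq 2$, the forms $h=y_1^q$, $g_i^q$ and $\varphi^q$ belong to $H^0_*(\II^2)$. So Lemma \ref{identities} yields the following relations in $\CC$:
\begin{eqnarray}
v_1\bar{g}_1+v_2\bar{g}_2+v_3\bar{g}_3 & = & 0,\label{r1}\\
u_j^q\,\bar{g}_k-u_k^q\,\bar{g}_j & = & v_i\,\bar{\varphi},\label{r2}\\
v_j^q\,\bar{y}_k-v_k^q\,\bar{y}_j & = & -u_i^{q^2}\bar{\varphi},\label{r3}\\
u_1^{q^2}\bar{y}_1+u_2^{q^2}\bar{y}_2+u_3^{q^2}\bar{y}_3 & = & 0.\label{r4}
\end{eqnarray}
Also, $h$ and $h^q$ vanish on $Z$. In other words,
\begin{equation}\label{r5}
\sum_{l=1}^3v_lu_l^q=0\quad\mbox{and}\quad\sum_{l=1}^3v_l^qu_l^{q^2}=0\quad\mbox{on } Z.
\end{equation}

\subsection{Proof of claim (1)}

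\begin{prop}\label{lci}
The scheme $Z$ is a locally complete intersection of codimension $3$. The sections $\bar{g}_j,\bar{g}_k,\bar{y}_i$ form a basis of $\CC$ on $V_i$, and the sections $\bar{y}_j,\bar{y}_k,\bar{g}_i$ form a basis of $\CC$ on $U_i$.
\end{prop}
\pr The sheaf $\CC$ is generated by the six sections $\bar{g}_l$, $\bar{y}_l$. On $V_i$, relations (\ref{r1}) and (\ref{r2}) express $\bar{g}_i$ and $\bar{\varphi}$ in terms of $\bar{g}_j$ and $\bar{g}_k$. The two relations (\ref{r3}) which involve $v_i^q$ then express $\bar{y}_j$ and $\bar{y}_k$ in terms of $\bar{y}_i$ and $\bar{\varphi}$. So $\bar{g}_j,\bar{g}_k,\bar{y}_i$ generate $\CC$ on $V_i$.

On $U_i$, relations (\ref{r4}) and (\ref{r3}) express $\bar{y}_i$ and $\bar{\varphi}$ in terms of $\bar{y}_j$ and $\bar{y}_k$. The two relations (\ref{r2}) which involve $u_i^q$ then express $\bar{g}_j$ and $\bar{g}_k$ in terms of $\bar{g}_i$ and $\bar{\varphi}$. So $\bar{y}_j,\bar{y}_k,\bar{g}_i$ generate $\CC$ on $U_i$.

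By Nakayama's lemma, at every $z\in Z$ the ideal $\II_z$ is generated by the three corresponding elements. By Lemma \ref{support} it has height $3$ in the regular local ring $\OO_{\PP^7,z}$. Hence those elements form a regular sequence, and their classes form a basis of $\CC_z$. \eop

\subsection{Proof of claim (2)}

We shall construct a generator of $\bigwedge^3\CC$ on $V$ and another one on $U$, and show that they agree on $U\cap V$.

\begin{lemma}\label{onV}
There are sections $\theta$ of $\bigwedge^2\CC$ and $\omega$ of $\bigwedge^3\CC$ over $V$ such that, for every $i$,
\[\bar{g}_j\wedge\bar{g}_k=v_i\,\theta,\qquad\theta\wedge\bar{y}_i=v_i^q\,\omega,\qquad\bar{\varphi}\wedge\bar{g}_i=-u_i^q\,\theta.\]
The section $\omega$ vanishes nowhere on $V$.
\end{lemma}
\pr Taking the exterior product of (\ref{r1}) with $\bar{g}_k$ we get
\[v_j\,\bar{g}_j\wedge\bar{g}_k=v_i\,\bar{g}_k\wedge\bar{g}_i.\]
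Hence the sections $\bar{g}_j\wedge\bar{g}_k/v_i$, defined on the sets $V_i$, glue to a section $\theta$ which satisfies the first formula on all of $V$.

On $V_i$ the section $\bar{\varphi}$ is a combination of $\bar{g}_j$ and $\bar{g}_k$, so $\theta\wedge\bar{\varphi}=0$ on $V$. By (\ref{r3}) it follows that
\[v_j^q\,\theta\wedge\bar{y}_k=v_k^q\,\theta\wedge\bar{y}_j.\]
Hence the sections $\theta\wedge\bar{y}_i/v_i^q$ glue to a section $\omega$ which satisfies the second formula. On $V_i$ we have
\begin{equation}\label{omega}
\omega=\frac{\bar{g}_j\wedge\bar{g}_k\wedge\bar{y}_i}{v_i^{q+1}}.
\end{equation}
So $\omega$ vanishes nowhere, by Proposition \ref{lci}.

It remains to check on each $V_i$ that $\bar{\varphi}\wedge\bar{g}_l=-u_l^q\,\theta$ for $l=1,2,3$. By (\ref{r2}),
\[v_i\,\bar{\varphi}\wedge\bar{g}_j=u_j^q\,\bar{g}_k\wedge\bar{g}_j=-u_j^qv_i\,\theta,\qquad
v_i\,\bar{\varphi}\wedge\bar{g}_k=-u_k^q\,\bar{g}_j\wedge\bar{g}_k=-u_k^qv_i\,\theta.\]
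This settles the cases $l=j$ and $l=k$. By (\ref{r1}) and (\ref{r5}) we have
\[\sum_{l=1}^3v_l\,(\bar{\varphi}\wedge\bar{g}_l+u_l^q\,\theta)=0,\]
and the case $l=i$ follows. \eop

\begin{lemma}\label{onU}
There are sections $\theta'$ of $\bigwedge^2\CC$ and $\omega'$ of $\bigwedge^3\CC$ over $U$ such that, for every $i$,
\[\bar{y}_j\wedge\bar{y}_k=u_i^{q^2}\theta',\qquad\theta'\wedge\bar{g}_i=u_i^q\,\omega',\qquad\bar{\varphi}\wedge\bar{y}_i=v_i^q\,\theta'.\]
The section $\omega'$ vanishes nowhere on $U$.
\end{lemma}
\pr We argue as in Lemma \ref{onV}. By (\ref{r4}), the sections $\bar{y}_j\wedge\bar{y}_k/u_i^{q^2}$ glue to a section $\theta'$. By (\ref{r3}), $\theta'\wedge\bar{\varphi}=0$. So (\ref{r2}) gives $u_j^q\,\theta'\wedge\bar{g}_k=u_k^q\,\theta'\wedge\bar{g}_j$, and the sections $\theta'\wedge\bar{g}_i/u_i^q$ glue to a section $\omega'$. On $U_i$ we have
\begin{equation}\label{omegaprime}
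\omega'=\frac{\bar{y}_j\wedge\bar{y}_k\wedge\bar{g}_i}{u_i^{q^2+q}},
\end{equation}
which vanishes nowhere by Proposition \ref{lci}.

By (\ref{r3}),
\[u_i^{q^2}\bar{\varphi}\wedge\bar{y}_j=v_j^q\,\bar{y}_j\wedge\bar{y}_k,\qquad
u_i^{q^2}\bar{\varphi}\wedge\bar{y}_k=v_k^q\,\bar{y}_j\wedge\bar{y}_k.\]
Thus $\bar{\varphi}\wedge\bar{y}_l=v_l^q\,\theta'$ on $U_i$ for $l=j,k$. The case $l=i$ follows because $\sum_lu_l^{q^2}(\bar{\varphi}\wedge\bar{y}_l-v_l^q\,\theta')=0$, by (\ref{r4}) and (\ref{r5}). \eop

\begin{prop}\label{det}
Let $d:=\deg y_1=q^5\gamma_1$. Then $\omega$ and $\omega'$ glue to a nowhere vanishing section of $(\bigwedge^3\CC)(2d)$ on $Z$.
\end{prop}
\pr We first compute the degrees, using (\ref{omega}) and (\ref{omegaprime}) with $i=1$. By (\ref{deg2}), the degree of $\omega$ is
\[q^3\bigl(\varepsilon_2+\varepsilon_3+q^2\gamma_1-(q+1)\alpha_1\bigr)=2q^5\gamma_1=2d.\]
The degree of $\omega'$ is $q^3\bigl(q^2(\gamma_2+\gamma_3)+\varepsilon_1-(q^2+q)\beta_1\bigr)$. We have $\varepsilon_1-q\beta_1=\delta$ and, from the table, $\gamma_2+\gamma_3-\beta_1=q^2+2q$. So this degree is $q^3(q^4+2q^3+\delta)=2d$ as well.

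Now fix any two indices $l$ and $r$. On $U\cap V$, Lemma \ref{onV} gives
\[\bar{\varphi}\wedge\bar{g}_l\wedge\bar{y}_r=-u_l^q\,\theta\wedge\bar{y}_r=-u_l^qv_r^q\,\omega,\]
while Lemma \ref{onU} gives
\[\bar{\varphi}\wedge\bar{g}_l\wedge\bar{y}_r=-\bar{\varphi}\wedge\bar{y}_r\wedge\bar{g}_l=-v_r^q\,\theta'\wedge\bar{g}_l=-u_l^qv_r^q\,\omega'.\]
Hence $\omega=\omega'$ on $U_l\cap V_r$. These sets cover $U\cap V$, and $Z=U\cup V$. \eop

\bigskip

Since $\det N_Z$ is the dual of $\bigwedge^3\CC$, Proposition \ref{det} shows that $\det N_Z\cong\OO_Z(2d)$. This is claim (2).

\subsection{Proof of claim (3)}

By Lemma \ref{support}, $\varphi=f^q$ lies in the saturation of $I:=(y_1,y_2,y_3,g_1,g_2,g_3)$. Consider the homomorphism from $R$ onto $K[b_2,c_2]$ which sends the other six coordinates to $0$. It kills $v_1,v_2,v_3,u_1,u_3,x_1,x_3$ and sends $f$ to $u_2x_2$. So it maps $I$ onto the monomial ideal
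\[\bigl(x_2^{q^2},\ u_2^{q+1}x_2\bigr),\]
and it maps $\varphi$ to the monomial $u_2^qx_2^q$. Here $u_2$ is a positive power of $b_2$ and $x_2$ is a positive power of $c_2$. As $q<q^2$ and $q<q+1$, neither generator divides $u_2^qx_2^q$. Therefore $\varphi\notin I$. This completes the proof of Theorem \ref{scheme}.

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{sec4}

Let $\mathrm{char}(K)=p>0$ and take $q=p$. By claims (1) and (2) of Theorem \ref{scheme}, we can apply Theorem \ref{construction} to $Z_q\subset\PP^7$, with
\[(f_1,\dots,f_6)=(y_1,y_2,y_3,g_1,g_2,g_3).\]
We obtain a vector bundle $F$ of rank $5$ on $\PP^7$ such that $H^1_*(F)$ maps onto $I^{\mathrm{sat}}/I$. By claim (3) of Theorem \ref{scheme}, this module is non-zero. So $H^1_*(F)\neq 0$, which proves Theorem \ref{main}.

Write $F$ as a direct sum of indecomposable bundles. As $F$ does not split, one of the summands has rank at least $2$, and its rank is at most $5$. This is claim (1) of Corollary \ref{cor}.

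For claim (2), let $\widehat{R}\cong K[[t_1,\dots,t_8]]$ be the completion of $R$ at the irrelevant ideal, let $X$ be its punctured spectrum and let $F_X$ be the pull-back of $F$ to $X$. By flat base change, $H^1(X,F_X)\cong H^1_*(F)\otimes_R\widehat{R}$. This is non-zero, because $H^1_*(F)$ is a non-zero graded module of finite length. On the other hand $H^1(X,\OO_X)=0$, since $\widehat{R}$ has depth $8$. Hence $F_X$ is not free.

\end{document}
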